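\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.4cm,vmargin=2.9cm]{geometry}

\newcommand{\NW}{\mathrm{NW}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\depththree}{\Sigma\Pi\Sigma}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{On the Limits of Depth Reduction in Small Characteristic,\\ at Depth 3 and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chillara and Mukhopadhyay proved that over a fixed finite field, $\depththree$
circuits for the iterated matrix multiplication polynomial $\IMM_{n,n}$ have size
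$2^{\Omega(n\log n)}$. We prove the same bound over \emph{every} field of fixed
positive characteristic, finite or infinite. For $d$ matrices in characteristic
$p$ our bound is $n^{\Omega(d/p)}$, and the dependence on $p$ is optimal: over
algebraically closed fields, the depth 3 complexity of $\IMM_{n,d}$ is
$n^{\Theta(d/p+\sqrt d)}$ for $d\le n^{1/10}$. Over a fixed finite field we also
find the exact leading term of the exponent: the complexity of $\IMM_{n,n}$ is
$2^{n\log_2 n\pm O(n)}$.

Next, we extend the argument to all depths. Over every field, circuits of constant
depth for $\IMM_{n,n}$ have size $2^{n^{\Omega(1)}}$, with no restriction on
homogeneity or fan-in. The previous bounds over arbitrary fields were
quasipolynomial. In fixed positive characteristic we obtain the tight bound
$n^{\Omega(\sqrt d)}$ at depths 4 and 5, again for $d\le n^{1/10}$.
\end{abstract}

\section{Introduction}

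Gupta, Kamath, Kayal and Saptharishi \cite{gkks} showed that depth 3 circuits are
very powerful in characteristic zero. With the refinement of Tavenas \cite{tav},
their result gives $\depththree$ circuits of size $n^{O(\sqrt d)}$ for every
polynomial of degree $d\le n$ that has circuits of size $n^{O(1)}$.

Small finite fields admit no such reduction. Over a fixed $\F_q$, Grigoriev and
Karpinski \cite{gk} proved a $2^{\Omega(n)}$ lower bound for the determinant.
Chillara and Mukhopadhyay \cite{cm} proved a $2^{cn\log n}$ lower bound, for
$q\geq3$, for the iterated matrix multiplication polynomial $\IMM_{n,n}$ and for a
design polynomial $\NW_{n,\epsilon}$. Their proof gives $c=1/(20q\ln q)$.

Both proofs count points of $\F_q^N$, and they say nothing about large fields. The
reduction of \cite{gkks} uses two resources: many scalars, and division by
factorials. This leaves open whether the scalars alone are enough for some
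nontrivial reduction.

\begin{question}\label{q}
Over an infinite field of fixed characteristic $p>0$, does every
$n^{O(1)}$-variate polynomial of degree $n$ in $\VP$ have $\depththree$ circuits
of size $2^{o(n\log n)}$?
\end{question}

We show that the answer is no.

Earlier bounds for these fields were much weaker. Limaye, Srinivasan and Tavenas
\cite{lst} proved superpolynomial lower bounds for all constant depths in
characteristic zero. Bhargav, Dutta and Saxena \cite{bds} improved the exponents,
and Forbes \cite{forbes} extended the bounds to all fields. These results need
degree $O(\log n)$, so they are at most quasipolynomial, even at depth 3. Orzel
\cite{orzel} used the degeneration of Newton's identities in characteristic $p$ to
prove a linear lower bound on the top fan-in of border depth 3 circuits.

Exponential bounds were known in more special settings. Over $\F_2$ they follow
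at every constant depth from Boolean lower bounds \cite{raz,smo}. Kumar and Saraf
\cite{ks} proved $n^{\Omega(\sqrt d)}$ for homogeneous depth 4 circuits over any
field. Over fixed finite fields, Kumar and Saptharishi \cite{ksap} proved
$2^{\Omega(\sqrt d)}$ for homogeneous depth 5 circuits, and Armand, Behera and
Tavenas \cite{abt} replaced homogeneity by a $d^{O(1)}$ bound on the fan-in of the
top product gates. Most recently, OpenAI \cite{oai} proved $n^{\Omega(\sqrt n)}$
for homogeneous depth 5 circuits computing $\IMM_{n,n}$ in characteristic zero.
Through the homogenization of \cite{sw}, this also applies to general depth 3
circuits in characteristic zero.

In the statements below $\delta=1/5000$, and $n$ is larger than an absolute
constant. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $\F$ be any field of characteristic $p>0$.
\begin{enumerate}
\item If $p\le n^{1/11}$ and $2\le d\le n$, then every $\depththree$ circuit over
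$\F$ computing $\IMM_{n,d}$ has size at least $n^{\delta d/p}$.
\item For fixed $p$ and fixed $0<\epsilon<1/2$, every $\depththree$ circuit over
$\F$ computing $\NW_{n,\epsilon}$ has size $2^{\Omega(n\log n)}$. The implied
constant depends only on $p$ and $\epsilon$.
\end{enumerate}
\end{theorem}

Taking $d=n$ answers Question~\ref{q}.

\begin{corollary}
In fixed positive characteristic, no choice of field allows all
$n^{O(1)}$-variate polynomials of degree $n$ in $\VP$ to be computed by
$\depththree$ circuits of size $2^{o(n\log n)}$.
\end{corollary}

In the original setting of \cite{cm}, a separate short argument raises the
constant $c$ to its optimal value.

\begin{theorem}\label{finite}
Over $\F_q$, every $\depththree$ circuit computing $\IMM_{n,d}$ has top fan-in at
least $n^{d-1}/\bigl(2q\,(8q)^{d/2}\bigr)$. For fixed $q$ and $0<\epsilon<1/2$,
the minimum top fan-in for each of $\IMM_{n,n}$ and $\NW_{n,\epsilon}$ is within a
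factor $2^{O(n)}$ of its number of monomials.
\end{theorem}

Next, we turn to larger depths. Put $\gamma_1=1$, $\gamma_2=2$ and
$\gamma_{\ell}=\gamma_{\ell-1}+\gamma_{\ell-2}+1$. The sequence begins
$1,2,4,7,12$ and grows like the Fibonacci numbers.

\begin{theorem}\label{deep}
Let $2\le d\le n^{1/10}$ and $\Delta\ge1$. Suppose that a circuit of size $s$ and
product-depth at most $\Delta$ computes $\IMM_{n,d}$ over a field $\F$.
\begin{enumerate}
\item For every $\F$, we have $s\ge n^{\delta\,d^{1/\gamma_{2\Delta}}}$.
\item If $\F$ has characteristic $p>0$, then
$s\ge n^{\delta\,d^{1/\gamma_{\Delta}}/p^2}$.
\end{enumerate}
\end{theorem}

Part 1 has exponents of the same order as those of \cite{bds,forbes}, but it holds
for polynomially large degree. It gives a $2^{n^{\Omega(1)}}$ lower bound at every
constant depth for $\IMM_{n,n}$, and hence, by Valiant's projections \cite{val},
for the determinant and the permanent. This answers Open Problem~1.2 of
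\cite{agkst}, which asks for exponential lower bounds at constant depth. For fixed
$p$ and $\Delta=2$, part 2 gives $n^{\Omega(\sqrt d)}$ for unrestricted circuits of
depth 4 or 5, which matches the standard depth 4 upper bound.

Finally, these results determine the depth 3 complexity over every algebraically
closed field.

\begin{corollary}\label{tight}
Let $\F$ be algebraically closed of characteristic $p$, where $p=\infty$ stands
for characteristic zero. For $2\le d\le n^{1/10}$, the smallest $\depththree$
circuit for $\IMM_{n,d}$ has size $n^{\Theta(d/p+\sqrt d)}$, with absolute implied
constants.
\end{corollary}

\subsection*{Proof Idea}

We work modulo the squares of the variables. In characteristic $p$, an element $Q$
with constant term $1$ then satisfies $Q^p=1$. So if $Q$ has low degree, its
inverse has low degree too. We deduce that a product of \emph{any number} of
affine forms with nonzero constant terms is, up to a scalar, a product of
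binomials $1+cx^S$ with $|S|\le p$. This fact takes the place of the rank
dichotomy in \cite{gk,cm}.

Now divide the variables into two groups, and fix a ratio between the two degrees
that no short monomial comes close to. Sort the binomials according to the side of
this ratio on which they fall. The product gate becomes a product of just
\emph{two} factors, and every high degree component of either factor is far from
the ratio. We call such components lopsided. Modulo polynomially many lopsided
elements, the gate has low degree. This step can be repeated up the circuit, and
it never pays a factor exponential in the degree. It follows that the output lies
in an ideal with few lopsided generators. A rank measure shows that our
polynomials lie in no such ideal.

Several ingredients come from earlier work. Exploiting an imbalance between two
groups of variables is the idea of \cite{lst}, developed further in \cite{agkst}.
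The choice of ratio that leads to Fibonacci exponents follows \cite{bds}. Our rank
measure is a weighted, squarefree version of the operator rank of \cite{oai}, and
bounding it through a smaller intermediate space is their idea. Discarding
non-multilinear monomials goes back to \cite{klss}. The projection of $\IMM$ that
we use is the word polynomial of \cite{lst}, modified so that its blocks overlap.
The new steps are the factorization into binomials, the two-factor reduction of
arbitrary product gates, and a nearly optimal rank bound for this projection that
holds over every field.

\section{Organization}

Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:circuits}
gives the structural result for circuits, and Section~\ref{sec:rank} gives the
rank bounds for the two polynomial families. Theorems~\ref{main} and~\ref{finite}
are proved in Section~\ref{sec:three}. Theorem~\ref{deep} and
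Corollary~\ref{tight} are proved in Section~\ref{sec:deep}.
Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Arithmetic Circuits}

The leaves of a circuit are variables or scalars. Sum gates compute linear
combinations and product gates compute products, both with unbounded fan-in. The
\emph{size} is the number of nodes. The \emph{product-depth} of a node is the
largest number of product gates on a path from a leaf to that node, the node
included. The product-depth of a circuit is that of its output. Thus $\depththree$
circuits have product-depth $1$, and $\Sigma\Pi\Sigma\Pi$ and
$\Sigma\Pi\Sigma\Pi\Sigma$ circuits have product-depth $2$.

A \emph{projection} substitutes variables and scalars for variables. It increases
neither size nor product-depth. A circuit over $\F$ is also a circuit over
$\overline\F$, so in proving Theorems~\ref{main} and~\ref{deep} we may assume that
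$\F$ is infinite.

\subsubsection*{The Squarefree Algebra}

Let $X=\{x_1,\dots,x_N\}$ be partitioned into sets $Y$ and $Z$, and put
\[
A=\F[X]/(x_1^2,\dots,x_N^2).
\]
The monomials $x^S=\prod_{x\in S}x$ for $S\subseteq X$ form a basis of $A$. We
identify multilinear polynomials with elements of $A$. The \emph{degree} of an
element is the largest $|S|$ such that $x^S$ occurs in it.

The \emph{bidegree} of $x^S$ is $(|S\cap Y|,|S\cap Z|)$. We write $A_{i,j}$ for
the span of the monomials of bidegree $(i,j)$, and call its members
\emph{bihomogeneous}. Every element is a sum of at most $(N+1)^2$ bihomogeneous
\emph{components}. An ideal with bihomogeneous generators contains all components
of each of its members.

\subsubsection*{Imbalance}

\begin{definition}
Fix a slope $\theta\in[1/2,1]$ and a threshold $T>0$. The \emph{imbalance} of the
bidegree $(i,j)$, and of its elements, is $w(i,j)=i-\theta j$. A bihomogeneous
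element is \emph{balanced} if $w=0$ and \emph{lopsided} if $|w|\ge T$. For real
$t\ge1$, put
\[
\kappa(t)=\min\Bigl\{\frac{|w(i,j)|}{i+j}\;:\;i,j\in\mathbb Z_{\ge0},\ 0<i+j\le t\Bigr\}.
\]
\end{definition}

Imbalance is additive under multiplication. Lopsided elements have zero constant
term.

\subsection{The Polynomial Families}

The polynomial $\IMM_{n,d}$ is the $(1,1)$ entry of a product of $d$ generic
$n\times n$ matrices. It has $n^{d-1}$ monomials. For $d\ge2$ it depends on at
least $n$ variables, so every circuit for it has size at least $n$.

For a prime power $n$, identify $[n]$ with $\F_n$ and let
\[
\NW_{n,\epsilon}=\sum_{\substack{h\in\F_n[z]\\ \deg h<\epsilon n}}
x_{1,h(1)}x_{2,h(2)}\cdots x_{n,h(n)} .
\]
The variables $x_{i,1},\dots,x_{i,n}$ form the $i$th \emph{row}. With
$r=\lceil\epsilon n\rceil$, there are $n^r$ monomials, and a monomial is
determined by its variables in any $r$ rows.

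\section{Circuits Modulo Lopsided Elements}\label{sec:circuits}

Two elements of $A$ are \emph{congruent at cost $r$} if their difference lies in
an ideal generated by at most $r$ lopsided elements. An element is
\emph{$t$-split} if it is a scalar times a product of binomials $1+cx^S$ with
$c\in\F$ and $1\le|S|\le t$. A product of $t$-split elements is $t$-split.

Let $A_t^+$ be the subalgebra generated by the monomials of degree at most $t$ and
positive imbalance. Define $A_t^-$ in the same way with negative imbalance.

\subsubsection*{From split elements to low degree}

\begin{lemma}\label{trim}
Suppose that $\kappa(t)>0$.
\begin{enumerate}
\item Every element of $A_t^+\cup A_t^-$ is congruent at cost $(N+1)^2$ to an
element of degree at most $T/\kappa(t)$.
\item Every $t$-split element is congruent at cost $2(N+1)^2$ to an element of
degree at most $2T/\kappa(t)$.
\end{enumerate}
\end{lemma}

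\begin{proof}
By additivity, a monomial of degree $e$ in $A_t^+$ has $w\ge\kappa(t)e$, and one
in $A_t^-$ has $w\le-\kappa(t)e$. So all components of degree greater than
$T/\kappa(t)$ are lopsided. Deleting them proves part 1.

Since $\kappa(t)>0$, no monomial of degree between $1$ and $t$ is balanced.
Grouping binomials by the sign of their imbalance writes a $t$-split element as
$H^+H^-$ with $H^\pm\in A_t^\pm$. Apply part 1 to both factors.
\end{proof}

\subsubsection*{From low degree to split elements}

\begin{lemma}\label{factor}
Let $D\geq1$, and let $Q\in A$ have degree at most $D$ and nonzero constant term.
\begin{enumerate}
\item In characteristic $p>0$, the element $Q$ is $pD$-split.
\item Over any field, if $\kappa(D)>0$, then $Q$ is congruent at cost $2(N+1)^4$
to a $(D+2T/\kappa(D))$-split element.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale $Q$ to have constant term $1$. Let $Q_i$ be obtained from $Q$ by setting
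$x_{i+1},\dots,x_N$ to zero. Then $Q_0=1$ and $Q_N=Q$. Each $Q_i$ is invertible,
because $1-Q_i$ is nilpotent. Telescoping gives
\[
Q=\prod_{i=1}^N Q_iQ_{i-1}^{-1}
 =\prod_{i=1}^N\bigl(1+(Q_i-Q_{i-1})\,Q_{i-1}^{-1}\bigr).
\]
Suppose that, modulo some ideal $J$, each $Q_{i-1}^{-1}$ is congruent to an
element $V_i$ of degree at most $D'$. Write $(Q_i-Q_{i-1})V_i=\sum_S c_Sx^S$.
Every $S$ that occurs contains $x_i$ and has size at most $D+D'$. Since $x_i^2=0$,
\[
1+\sum_S c_Sx^S=\prod_S(1+c_Sx^S).
\]
Hence $Q$ is congruent modulo $J$ to a $(D+D')$-split element. It remains to find
$J$ and $D'$.

In characteristic $p$, the $p$th power map is additive and kills every nonconstant
monomial of $A$. So $Q_i^p=1$ and $Q_i^{-1}=Q_i^{p-1}$. Take $J=0$ and
$D'=(p-1)D$.

For part 2, write $1-Q_i=U_++U_-$, where $U_\pm\in A_D^\pm$ have zero constant
term. Then
\[
Q_i^{-1}=\sum_{a,b=0}^{N}\binom{a+b}{a}U_+^{\,a}\,U_-^{\,b}.
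\]
Apply Lemma~\ref{trim}(1) to each of the $2(N+1)$ elements $U_+^a$ and $U_-^b$,
for every $i<N$. The total cost is at most $2(N+1)^4$, and we may take
$D'=2T/\kappa(D)$.
\end{proof}

\subsubsection*{The whole circuit}

\begin{prop}\label{structure}
Let $f$ be a multilinear homogeneous polynomial over an infinite field, computed
by a circuit of size $s$ and product-depth at most $\Delta$. Let
\[
1\le D_0\le D_1\le\dots\le D_\Delta<\deg f,\qquad 1\le t_1\le\dots\le t_\Delta
\]
be real numbers. Suppose that, for each $1\le\ell\le\Delta$, we have
$\kappa(t_\ell)D_\ell\ge2T$ and one of the following holds:
\begin{enumerate}
\item[(i)] the characteristic is $p>0$, and $t_\ell\ge pD_{\ell-1}$;
\item[(ii)] $\kappa(D_{\ell-1})>0$, and
$t_\ell\ge D_{\ell-1}+2T/\kappa(D_{\ell-1})$.
\end{enumerate}
Then $f$ lies in an ideal of $A$ generated by at most $4s(N+1)^4$ lopsided
elements.
\end{prop}

\begin{proof}
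Choose $\xi\in\F^N$ at which every nonzero polynomial computed at a node is
nonzero. Substitute $X+\xi$ for $X$, and then pass to $A$. The value of every node
is now either zero or has nonzero constant term.

We visit the nodes from the leaves upwards and enlarge an ideal $J$, which is
initially zero. For a node of product-depth $\ell$ with value $Q\ne0$, we ensure
the following.
\begin{enumerate}
\item[(a)] $Q$ is congruent modulo $J$ to an element of degree at most $D_\ell$.
\item[(b)] If $\ell<\Delta$, then $Q$ is congruent modulo $J$ to a
$t_{\ell+1}$-split element.
\end{enumerate}
Property (a) holds at a leaf, and a sum gate inherits it from its inputs. The
inputs of a product gate with nonzero value are nonzero and have product-depth
less than $\ell$. By (b) for these inputs, $Q$ is congruent to a $t_\ell$-split
element. Lemma~\ref{trim}(2) gives (a) after adding $2(N+1)^2$ generators to $J$.

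The element supplied by (a) has the same nonzero constant term as $Q$, since
members of $J$ have zero constant term. Lemma~\ref{factor} therefore gives (b)
after adding at most $2(N+1)^4$ further generators.

At the end, $J$ has at most $4s(N+1)^4$ generators, all lopsided. By (a) at the
output, every component of $f(X+\xi)$ of degree greater than $D_\Delta$ lies in
$J$. The components of degree $\deg f$ add up to $f$.
\end{proof}

\section{Ranks of the Polynomial Families}\label{sec:rank}

Fix a real number $u>1$ and put $v=u^{-\theta}$, so that $1/u\le v<1$. Choose a
random set $\mathbf S\subseteq X$ by including variables independently: each
variable of $Y$ with probability $u/(1+u)$, and each variable of $Z$ with
probability $v/(1+v)$. A given set of bidegree $(i,j)$ is chosen with probability
\[
\pi_{i,j}=\frac{u^iv^j}{(1+u)^{|Y|}(1+v)^{|Z|}}
=\frac{u^{w(i,j)}}{(1+u)^{|Y|}(1+v)^{|Z|}}.
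\]
In particular $\sum_{i,j}\pi_{i,j}\dim A_{i,j}=1$. For bihomogeneous $f$, define
\[
\Gamma(f)=\sum_{i,j\ge0}\pi_{i,j}\,\dim(fA_{i,j}).
\]
This measure is subadditive on each $A_{k,m}$. It is also multiplicative for
polynomials $f',f''$ on disjoint sets of variables, each measured in its own
algebra. Indeed, $A=A'\otimes A''$, and multiplication by $f'f''$ maps the
summands $A'_{i,j}\otimes A''_{i',j'}$ into distinct summands. On each summand,
both the ranks and the weights multiply.

\begin{lemma}\label{upper}
If a balanced element $f$ lies in an ideal generated by $r$ lopsided elements,
then $\Gamma(f)\le r\,u^{-T}$.
\end{lemma}

\begin{proof}
Taking components, we write $f$ as a sum of at most $r$ products $gh$ of
bihomogeneous elements, with $g$ lopsided and with the bidegrees of $g$ and $h$
adding up to that of $f$. The imbalances of $g$ and $h$ add up to zero. So one of
the two factors has a bidegree $(i',j')$ with $w(i',j')\ge T$. Multiplying by that
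factor first shows that $\dim(ghA_{i,j})\le\dim A_{i+i',j+j'}$. Also
$\pi_{i,j}\le u^{-T}\pi_{i+i',j+j'}$. Summing over $i,j$ gives
$\Gamma(gh)\le u^{-T}$.
\end{proof}

Consequently, if $f$ is balanced and the hypotheses of
Proposition~\ref{structure} hold, then
\begin{equation}\label{master}
s\ \ge\ \frac{\Gamma(f)\,u^{T}}{4(N+1)^4}.
\end{equation}
The next lemma bounds $\Gamma$ from below over every field.

\begin{lemma}\label{isolate}
Let $f=\sum_{C\in\C}x^C$, where $\C$ is a family of sets of bidegree $(k,m)$.
Suppose that, for every $C\in\C$,
\[
\sum_{C'\in\C\setminus\{C\}}u^{-|(C'\setminus C)\cap Y|}\le\frac14,
\qquad
\sum_{C'\in\C\setminus\{C\}}v^{|(C'\setminus C)\cap Z|}\le\frac14 .
\]
Then $\Gamma(f)\ge\frac12|\C|\,u^{-k}e^{-(k+m)v}$.
\end{lemma}

\begin{proof}
Say that $S$ \emph{isolates} $C$ if $C$ is the only member of $\C$ disjoint from
$S$, and also the only member contained in $S\cup C$. In that case
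$fx^S=x^{S\cup C}$. The set $S\cup C$ determines $C$, and hence $S$. So distinct
isolating sets give distinct monomials, and
\[
\Gamma(f)\ge\Pr[\mathbf S\text{ isolates some }C]
=\sum_{C\in\C}\Pr[\mathbf S\text{ isolates }C].
\]
The event $\mathbf S\cap C=\emptyset$ has probability
$(1+u)^{-k}(1+v)^{-m}\ge u^{-k}e^{-(k+m)v}$. Condition on it. Another member $C'$
is disjoint from $\mathbf S$ with probability at most
$u^{-|(C'\setminus C)\cap Y|}$. It is contained in $\mathbf S\cup C$ with
probability at most $v^{|(C'\setminus C)\cap Z|}$. By a union bound, $\mathbf S$
isolates $C$ with conditional probability at least $1/2$.
\end{proof}

\subsection*{The rank of a projection of $\IMM_{n,d}$}

\begin{lemma}\label{imm}
Let $k,m,G$ be positive integers with $2\le k\le m\le2k$, $k+m\le n^{1/10}$ and
$G(k+m)\le d\le n$. Put $\theta=k/m$, $a=\lfloor\frac12\log_2n\rfloor$ and
$u=2^a$. Then $\IMM_{n,d}$ has a multilinear projection $f$ of bidegree $(Gk,Gm)$
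on $N\le n^2$ variables with $\Gamma(f)\ge u^{-2G}$.
\end{lemma}

\begin{proof}
Put $b=\theta a$ and $B=a(k-1)$. Then $ak=bm$ and
$v=2^{-b}\le u^{-1/2}=O(n^{-1/4})$. Define the \emph{windows}
\[
I_i=[B]\cap\bigl(a(i-2),\,ai\bigr]\quad(1\le i\le k),\qquad
I'_j=[B]\cap\bigl(b(j-2),\,bj\bigr]\quad(1\le j\le m).
\]
Take a variable $y_{i,\tau}\in Y$ for each $\tau\in\{0,1\}^{I_i}$, and a variable
$z_{j,\tau}\in Z$ for each $\tau\in\{0,1\}^{I'_j}$. Each window has at most
$2^{2a}\le n$ variables. Let
\[
f_0=\sum_{\sigma\in\{0,1\}^B}\ \prod_{i=1}^k y_{i,\sigma|I_i}\ \prod_{j=1}^m z_{j,\sigma|I'_j}.
\]
The windows cover $[B]$, so $f_0$ has $2^B=u^{k-1}$ distinct monomials.

\emph{The rank of $f_0$.} We check the second hypothesis of Lemma~\ref{isolate}.
Since $b(m-1)\ge B$, the \emph{cells} $U_j=[B]\cap(b(j-1),bj]$ for $1\le j<m$
partition $[B]$. We have $I'_j=U_{j-1}\cup U_j$, where $U_0=U_m=\emptyset$.

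Fix $\sigma$. For $\sigma'\ne\sigma$, let $E\subseteq[m-1]$ index the cells on
which $\sigma'$ differs from $\sigma$. Suppose that $E$ consists of $r\ge1$
maximal runs of consecutive integers. Then the two strings differ on exactly
$|E|+r$ of the windows $I'_j$. A run of $h$ cells contains at most $bh+1$
positions, so at most $2^{b|E|+r}$ strings $\sigma'$ give the same $E$. There are
at most $m^{2r}$ sets $E$ with $r$ runs. The sum in Lemma~\ref{isolate} is
therefore at most
\[
\sum_{r\ge1}m^{2r}\,2^{r}v^{r}\le\frac14,
\]
because $m^2v=O(n^{-1/20})$. The first hypothesis follows in the same way, with
$(a,k,1/u)$ in place of $(b,m,v)$. Hence
$\Gamma(f_0)\ge\frac1{2u}e^{-(k+m)v}\ge u^{-2}$.

\emph{$f_0$ is a projection.} Let $d_0=k+m$. List the windows by their right
endpoints $ai$ or $bj$, and call these endpoints $e_1\le\dots\le e_{d_0}$. Put
$W_0=\emptyset$ and $W_r=[B]\cap(e_r-2a,e_r]$. Then $W_r$ contains the $r$th
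window and has at most $2a$ elements.

Let $M_r$ be the matrix with rows indexed by $\{0,1\}^{W_{r-1}}$ and columns
indexed by $\{0,1\}^{W_r}$, defined as follows. If the two indices disagree on
$W_{r-1}\cap W_r$, the entry is zero. Otherwise it is the variable of the $r$th
window that the column index selects.

Each position of $[B]$ belongs to $W_r$ for a nonempty interval of values of $r$.
So consistent sequences of indices correspond bijectively to strings $\sigma$, and
$f_0$ is the sum of the entries of the row vector $M_1\cdots M_{d_0}$. Since
$e_{d_0-1}=e_{d_0}=ak$, the last matrix is diagonal. Replace it by the column of
its diagonal entries, and pad all the matrices with zeros to size $n\times n$.
This exhibits $f_0$ as a projection of $\IMM_{n,d_0}$.

Finally, let $f$ be the product of $G$ copies of $f_0$ on disjoint variables.
Concatenating their matrices and appending identity matrices shows that $f$ is a
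projection of $\IMM_{n,d}$. It has at most $dn\le n^2$ variables, and
$\Gamma(f)=\Gamma(f_0)^G\geq u^{-2G}$.
\end{proof}

In this lemma $u>\sqrt n/2$. For large $n$ we thus have $u\ge n^{1/3}$ and
$4(N+1)^4\le u^{17}$. For this projection, inequality \eqref{master} gives
\begin{equation}\label{masterimm}
s\ \ge\ u^{\,T-2G-17}.
\end{equation}

\subsection*{The rank of a projection of $\NW_{n,\epsilon}$}

\begin{lemma}\label{nw}
Fix an integer $P\ge2$ and $0<\epsilon<P/(2P+1)$, and let $\theta=P/(P+1)$. For
large $n$, the polynomial $\NW_{n,\epsilon}$ has a balanced multilinear projection
$f$ of degree at least $n-2P$ with $\Gamma(f)\ge2^{-O(n)}$, for some
$u\ge n^{\epsilon}$.
\end{lemma}

\begin{proof}
Let $g=\lfloor n/(2P+1)\rfloor$, $k=gP$, $m=g(P+1)$ and
$r=\lceil\epsilon n\rceil$. Let $Y$ consist of the first $k$ rows and $Z$ of the
next $m$ rows. Set all other variables to $1$. The ratio $r/k$ tends to a limit in
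$(2\epsilon,1)$, so the $n^r$ monomials stay distinct. Define $u$ by
$u^k=v^{-m}=2^nn^r$. For large $n$ we have $n^\epsilon\le u\le n$ and $1/v\le n$.

Given a monomial and $j$ rows, at most $n^{r-j}$ \emph{other} monomials agree with
it on those rows. (There are none when $j\ge r$.) So the two sums in
Lemma~\ref{isolate} are at most
\[
\sum_{j}\binom kj n^{r-j}u^{j-k}=2^{-n}\Bigl(1+\frac un\Bigr)^k\le2^{k-n},
\qquad
\sum_{j}\binom mj n^{r-j}v^{m-j}=2^{-n}\Bigl(1+\frac1{vn}\Bigr)^m\le2^{m-n}.
\]
Both are below $1/4$, since $k\le m\le2n/3$. Therefore
$\Gamma(f)\ge\frac12\,2^{-n}e^{-n}$.
\end{proof}

\section{The Lower Bounds at Depth 3}\label{sec:three}

\subsubsection*{Fixing the parameters}

Let the characteristic be $p>0$. Take an integer $P\ge p$ and put
$\theta=P/(P+1)$. We claim that
\[
\kappa(P)\ge\frac1{2(P+1)}.
\]
Let $0<i+j\le P$, and note that $(P+1)\,w(i,j)=i+P(i-j)$. If $i\ge j$, this is at
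least $i\ge(i+j)/2$. If $i<j$, then $i<P/2$, so it is at most
$i-P\le-P/2\le-(i+j)/2$. This proves the claim.

For a balanced multilinear polynomial $f$ of degree at least $2$, set
\begin{equation}\label{params}
\Delta=1,\qquad D_0=1,\qquad t_1=P,\qquad D_1=\tfrac34\deg f,\qquad
T=\frac{\deg f}{8P}.
\end{equation}
Since $P\ge2$, we have $\kappa(t_1)D_1\ge2T$. So Proposition~\ref{structure}
applies, with condition (i).

\begin{proof}[Proof of Theorem~\ref{main}]
For part 1, the trivial bound $s\ge n$ suffices when $d<760p$. Otherwise take
$P=p$, $k=16p$ and $m=16(p+1)$. Then $32p\le k+m\le40p\le n^{1/10}$. Apply
Lemma~\ref{imm} with $G=\lfloor d/(k+m)\rfloor\ge d/(40p)-1$. In \eqref{params} we
get $T\ge4G$. By \eqref{masterimm},
\[
s\ \ge\ u^{2G-17}\ \ge\ u^{d/(20p)-19}\ \ge\ u^{d/(40p)}\ \ge\ n^{d/(120p)}.
\]

For part 2, fix $P\ge p$ with $P/(2P+1)>\epsilon$. Lemma~\ref{nw} and
\eqref{master}, with the parameters \eqref{params} and $N\le n^2$, give
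$s\ge n^{\epsilon(n-2P)/(8P)}\,2^{-O(n)}=2^{\Omega(n\log n)}$.
\end{proof}

\subsection*{The exact exponent over small finite fields}

Let $\partial_k(f)$ be the dimension of the span of the partial derivatives of $f$
of order $k$, the measure of Nisan and Wigderson \cite{nw}. As in \cite{gk,cm}, we
use the fact that a gate of high rank vanishes to high order at most points. We
average over the point instead of fixing a rank threshold, and we need no covering
argument.

\begin{lemma}\label{average}
If a homogeneous polynomial $f$ of degree $d$ over $\F_q$ is a sum of $s$ products
of affine forms, then $\partial_k(f)\le s\,2^d(2q)^{k+1}$ for every $k$.
\end{lemma}

\begin{proof}
For one of the products $H$ and a point $\xi\in\F_q^N$, let $H_\xi$ be the
homogeneous part of degree $d$ of $H(X+\xi)$. For every $\xi$ we have
$f=\sum_H H_\xi$. Since $\partial_k$ is subadditive, it suffices to show that
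$\mathbb E_\xi\,\partial_k(H_\xi)\le2^d(2q)^{k+1}$ for uniformly random $\xi$.

Suppose that the linear parts of the factors of $H$ span a space of dimension $r$.
Then $H_\xi$ is a polynomial in $r$ linear forms, and the chain rule gives
$\partial_k(H_\xi)\le\binom{r+k}{k}$. Choose $r$ factors with independent linear
parts, and let $\nu$ of them vanish at $\xi$. If $\nu>d$, then $H_\xi=0$. The
values of these factors at $\xi$ are independent and uniform. So, with
$\eta=1-1/(2q)$,
\[
\Pr[\nu\le d]\le2^d\,\mathbb E\,2^{-\nu}=2^d\eta^r .
\]
Finally,
$\binom{r+k}{k}\eta^r\le\sum_{j\ge0}\binom{j+k}{k}\eta^j=(1-\eta)^{-k-1}=(2q)^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
A monomial of $\IMM_{n,d}$ is determined by its variables in the even-numbered
matrices, and also by its variables in the odd-numbered matrices. Differentiating
with respect to the former gives $n^{d-1}$ distinct monomials. So
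$\partial_{\lfloor d/2\rfloor}(\IMM_{n,d})\ge n^{d-1}$. Similarly, for
$r=\lceil\epsilon n\rceil\le n/2$, differentiating in the first $r$ rows gives
$\partial_r(\NW_{n,\epsilon})\ge n^r$. Now apply Lemma~\ref{average}. In both
cases the number of monomials is an upper bound on the minimum top fan-in.
\end{proof}

\section{The Lower Bounds at Larger Depths}\label{sec:deep}

We need a slope for which $\kappa$ is large at several scales at once. As in
\cite{bds}, the scales grow according to a Fibonacci recurrence.

\begin{lemma}\label{slope}
Let $P\ge1$, $R\ge4$ and $K\ge1$ be integers. Put $\beta_0=2$, $\beta_1=2P+1$ and
$\beta_{\ell+1}=R\beta_{\ell-1}\beta_\ell+\beta_{\ell-1}$. There are integers
$2\le k\le m\le2k$ such that
\[
\beta_{K+1}/2<k+m\le(8RP)^{\gamma_K}
\]
and, for $\theta=k/m$ and all $1\le\ell\le K$,
\[
\kappa(\beta_\ell/2)\cdot\beta_{\ell+1}/2\ \ge\ R/4 .
\]
\end{lemma}

\begin{proof}
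Put $\alpha_0=1$, $\alpha_1=P$ and
$\alpha_{\ell+1}=R\beta_{\ell-1}\alpha_\ell+\alpha_{\ell-1}$. By induction,
$\alpha_\ell/\beta_\ell\in[1/3,1/2]$ and
$\alpha_\ell\beta_{\ell-1}-\alpha_{\ell-1}\beta_\ell=(-1)^\ell$. Let
$\rho=\alpha_K/\beta_K$, and define $k,m$ by
\[
k=R\beta_{K-1}\alpha_K,\qquad k+m=R\beta_{K-1}\beta_K .
\]
Then $2\le k\le m\le2k$ and $\beta_{K+1}/2<k+m\le\beta_{K+1}$.

We have $\beta_{\ell+1}\le(R+1)\beta_\ell\beta_{\ell-1}$. With
$M=2(R+1)(2P+1)\le8RP$, this gives $\beta_2\le M$ and $\beta_3\le M^2$. By
induction, $\beta_{\ell+1}\le M^{\gamma_\ell}$ for all $\ell\ge1$, which proves
the upper bound on $k+m$.

Let $1\le\ell\le K$. The difference $\rho-\alpha_{\ell-1}/\beta_{\ell-1}$ equals
$\sum_{j=\ell}^K(-1)^j/(\beta_{j-1}\beta_j)$. In absolute value, each term is at
most half the previous one. Hence
\[
\frac1{2\beta_{\ell-1}\beta_\ell}\le
\Bigl|\rho-\frac{\alpha_{\ell-1}}{\beta_{\ell-1}}\Bigr|
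\le\frac1{\beta_{\ell-1}\beta_\ell}.
\]
Now let $0<i+j\le\beta_\ell/2$. The fraction $i/(i+j)$ either equals
$\alpha_{\ell-1}/\beta_{\ell-1}$ or differs from it by at least
$2/(\beta_{\ell-1}\beta_\ell)$. In both cases, using $\rho=\theta/(1+\theta)$,
\[
\frac{|w(i,j)|}{i+j}=(1+\theta)\Bigl|\frac i{i+j}-\rho\Bigr|
\ge\frac1{2\beta_{\ell-1}\beta_\ell}\ge\frac{R}{2\beta_{\ell+1}} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deep}]
Put $\lambda=d^{1/\gamma_{2\Delta}}/128$ in part 1, and
$\lambda=d^{1/\gamma_\Delta}/(128p^2)$ in part 2. It is enough to prove that
$s\ge n^{\lambda/39}$. This is trivial if $\lambda<39$, so assume that
$T=\lfloor\lambda\rfloor\ge39$.

For part 1, apply Lemma~\ref{slope} with $P=1$, $R=16T$ and $K=2\Delta$. Set
\[
t_\ell=\beta_{2\ell}/2,\qquad D_\ell=\beta_{2\ell+1}/2 .
\]
For $1\le\ell\le\Delta$, the lemma gives $\kappa(t_\ell)D_\ell\ge4T$ and
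$\kappa(D_{\ell-1})\,t_\ell\ge4T$. Since also $D_{\ell-1}\le t_\ell/2$, condition
(ii) of Proposition~\ref{structure} holds.

For part 2, apply Lemma~\ref{slope} with $P=p$, $R=8pT$ and $K=\Delta$. Set
\[
t_\ell=\beta_\ell/2,\qquad D_\ell=\beta_{\ell+1}/(2p).
\]
Then $\kappa(t_\ell)D_\ell\ge2T$ and $t_\ell=pD_{\ell-1}$, so condition (i) holds.

In both cases the two sequences are increasing, $D_0\ge1$, and
$D_\Delta<k+m\le(8RP)^{\gamma_K}\le d$. Take the projection of Lemma~\ref{imm}
with $G=1$. By \eqref{masterimm},
$s\ge u^{T-19}\ge n^{T/6}\ge n^{\lambda/39}$.
\end{proof}

\subsection*{Tightness}

Let $1\le t\le d$, and cut the $d$ matrices into $g=\lceil d/t\rceil$ consecutive
blocks of at most $t$ matrices. This writes $\IMM_{n,d}$ as a sum of $n^{g-1}$
products $Q_1\cdots Q_g$. Here $Q_j$ is multilinear and homogeneous of degree
$d_j\le t$, with at most $n^t$ monomials. For $t=\lfloor\sqrt d\rfloor$ this is
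the depth 4 circuit of size $n^{O(\sqrt d)}$ mentioned after Theorem~\ref{deep}.

The depth 3 upper bound below is the reduction of \cite{gkks}, in the form used in
\cite{kumar}, applied with blocks shorter than the characteristic.

\begin{proof}[Proof of Corollary~\ref{tight}]
The lower bound follows from Theorem~\ref{main} when $p\le\sqrt d$. Otherwise it
follows from Theorem~\ref{deep}(1) with $\Delta=1$.

For the upper bound, take $t=\min(p-1,\lfloor\sqrt d\rfloor)$. Then $d_j!\ne0$ in
$\F$. By polarization, each monomial of $Q_j$ is a linear combination of at most
$2^{t}$ powers $L^{d_j}$ of linear forms. As $\F$ is algebraically closed, we get
$Q_j=\sum_iL_{j,i}^{d_j}$ with at most $(2n)^t$ terms. So $Q_1\cdots Q_g$ is the
coefficient of $\zeta^d$ in
\[
\prod_{j=1}^g\Bigl(\prod_i\bigl(1+\zeta^{d_j}L_{j,i}^{d_j}\bigr)-1\Bigr).
\]
This expression has degree at most $d(2n)^t$ in $\zeta$. For each scalar $\zeta$,
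it is a signed sum of $2^g$ products of at most $d(2n)^t$ affine forms.
Interpolation in $\zeta$ gives a $\depththree$ circuit for $\IMM_{n,d}$ of size
$n^{O(d/t+t)}=n^{O(d/p+\sqrt d)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The determinant cannot replace $\IMM_{n,n}$ in Theorem~\ref{main}. Houston,
Goucher and Johnston \cite[Theorem~1]{hgj} write the $n\times n$ determinant as a
sum over the partial partitions of $[n]$. A partial partition with $j$ parts
contributes $\pm j!$ times a product of linear forms. In characteristic $p$, at
most $p^n$ of these terms survive. Their formula therefore already settles the
closing question of \cite{cm}, on the side of the upper bound.

Two questions remain. The first is to find the true exponent at larger depths. In
fixed positive characteristic, the complexity of $\IMM_{n,d}$ at constant
product-depth $\Delta$ lies between $n^{\Omega(d^{1/\gamma_\Delta})}$ and the
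divide-and-conquer bound $n^{O(d^{1/\Delta})}$. These agree only for $\Delta\le2$.
The second is whether the bounds of Theorem~\ref{deep} continue to hold up to
$d=n$.

\end{document}
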